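\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}

\begin{document}

\begin{center}
\bf\large MONOTONE MULTIPLICITY FREE MANIFOLDS\\ WHICH ARE NOT FANO
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Every monotone symplectic toric manifold is a Fano variety, by Delzant's theorem. We show that this fails for non-abelian groups. We construct a compact monotone manifold of dimension twelve, with a multiplicity free Hamiltonian action of $Sp(2)$, whose symplectic form is not K\"ahler for any complex structure, invariant or not. More generally, no product of this manifold with a projective space is symplectic deformation equivalent to a Fano variety. Thus such examples exist in every even dimension at least twelve.
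\end{abstract}

{\small\textit{keywords}: multiplicity free manifolds, monotone symplectic manifolds, spherical varieties, Fano varieties.}

\bigskip

A compact symplectic manifold $(M,\omega)$ is called monotone if $c_1(M)=[\omega]$. The basic examples are the smooth Fano varieties. Conversely, by Kodaira's theorem, a monotone manifold with a compatible complex structure is a Fano variety. Such a structure need not exist: Fine and Panov \cite{FP} observed that certain twistor spaces of hyperbolic manifolds are monotone, although their fundamental group is infinite. One expects a large Hamiltonian symmetry group to force $M$ to be Fano, and the problem is to decide how large it has to be. For tori see \cite{CSS}, Problem 1.1 and \cite{KSZ}, Question (F). The answer is positive for toric manifolds by \cite{De}. There are positive results also for tall actions of complexity one \cite{CSS} and for GKM actions in dimension six \cite{CK}.

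For a compact connected group $K$, the most symmetric Hamiltonian manifolds are the multiplicity free ones, namely those whose symplectic reductions are all points. When $K$ is a torus these are the toric manifolds. Knop \cite{Kn} has classified them by their moment polytope and their generic stabilizer, and those with an invariant K\"ahler structure are the smooth projective spherical varieties (see \cite{HW}). Woodward \cite{Wo}, following Tolman \cite{To}, found a multiplicity free $U(2)$-manifold without invariant K\"ahler structures, and a general existence criterion is given in \cite{CPV}. The examples of Tolman and Woodward are not monotone. They leave open the non-abelian version of the toric statement: is every monotone multiplicity free manifold a Fano variety?

We show that the answer is no, even if one forgets the action and allows the symplectic form to be deformed (Theorem \ref{main}). We start from a spherical Fano sixfold $Y$, a $\PP^2$-bundle over the Grassmannian $Gr(2,4)$. It contains the twistor space of $S^4$ as a submanifold which is symplectic but not complex. A non-abelian symplectic cut, the operation used in \cite{Wo}, shows that this submanifold can be blown up with the monotone size. This gives our manifold $M$. It is simply connected and a maximal torus has finitely many fixed points on it.

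The criteria of \cite{To} and \cite{CPV} concern invariant complex structures, so we need a different obstruction. First we determine enough nef classes on a hypothetical Fano variety deformation equivalent to $M$. Here we use the relation between extremal rays, the hard Lefschetz theorem and Gromov--Witten invariants, which goes back to Ruan \cite{Ru} and Wi\'sniewski \cite{Wi1,Wi2}. Then we show that one of these classes has to contract a fourfold, on which the Hodge--Riemann relations fail. We do not decide whether $M$ is diffeomorphic to a Fano variety.

\section{Background and notations}

We collect here the definitions and the known results which we use. Manifolds are connected, varieties are complex and cohomology has real coefficients. We identify a class of top degree with its integral.

\subsection{Hamiltonian manifolds}\label{ham}

Let $K$ act on a compact symplectic manifold with moment map $\Phi$, and let $\lambda(m)$ be the point where the coadjoint orbit of $\Phi(m)$ meets the positive Weyl chamber. The image of $\lambda$ is the {\em moment polytope}. The manifold is {\em multiplicity free} if each non-empty fibre of $\lambda$ is one $K$-orbit.

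The circle is $\R/\Z$, and the standard K\"ahler forms of projective spaces and Grassmannians give area one to the lines. Let $\xi$ be a one-parameter subgroup of the maximal torus. The function $\langle\lambda,\xi\rangle$ is smooth where $\lambda$ is regular. There its Hamiltonian flow commutes with $K$, and it agrees with the action of $\xi$ at the points where $\Phi=\lambda$ (see \cite{GS1}).

Two symplectic manifolds are {\em deformation equivalent} if, after a diffeomorphism, their forms are joined by a path of symplectic forms. This preserves the Chern classes. All the K\"ahler forms of a given projective manifold are deformation equivalent.

\subsection{Cuts and blow-ups}\label{cuts}

Let $\Psi\geq0$ be a continuous function on a compact symplectic manifold $(Y,\omega)$. Suppose that on $\{\Psi<z_0\}$ it is smooth and generates a circle action, which is free outside the connected set $Z=\{\Psi=0\}$. Then $Z$ is a symplectic submanifold. Let $N$ be its normal bundle, and suppose that $N$ has complex rank three.

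For $0<z<z_0$, the {\em cut} at level $z$ is obtained from $\{\Psi\geq z\}$ by collapsing the circles in its boundary. It is the symplectic blow-up $M$ of $Y$ along $Z$ of size $z$ (see \cite{Le,GS2}). A Hamiltonian action which preserves $\Psi$ descends to $M$, with the same moment map. If $E$ is the class of the exceptional divisor $\PP(N)$, then the symplectic class of $M$ is $[\omega]-zE$ and $c_1(M)=c_1(Y)-2E$.

The topology of $M$ is as in the complex case (see \cite{Mc}). We have $\pi_1(M)=\pi_1(Y)$ and
\[H^*(M)=H^*(Y)\oplus H^{*-2}(Z)E\oplus H^{*-4}(Z)E^2 .\]
For $\alpha\in H^*(Y)$ the product $\alpha E$ depends only on $\alpha|_Z$. Writing $c(N)^{-1}=\sum s_i$, with $s_i=0$ for $i<0$, we have
\begin{equation}\label{segre}
\int_M\alpha E^i=(-1)^{i-1}\int_Z\alpha\, s_{i-3}\qquad(i\geq1).
\end{equation}

\subsection{Two results of Hodge theory}\label{hodge}

A class $L$ of degree two on a compact manifold of real dimension $2n$ is a {\em Lefschetz class} if $L^i:H^{n-i}\to H^{n+i}$ is bijective for every $i\geq0$. Let $\varphi:X\to X'$ be a morphism of projective varieties, with $X$ smooth of dimension $n$. It is {\em semismall} if every irreducible subvariety $\Sigma\subset X$ satisfies
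\[\dim\varphi(\Sigma)\geq n-2\,\mathrm{codim}\,\Sigma,\]
or equivalently if $\dim X\times_{X'}X\leq n$. We need the following theorems.

\begin{itemize}
\item[(A)] The pull-back of an ample class by $\varphi$ is a Lefschetz class if and only if $\varphi$ is semismall (see \cite{dCM1}, \S2).
\item[(B)] Let $F\subset X$ be an irreducible subvariety of dimension four, let $\eta$ be an ample class on $X$ and let $r$ be a real class of type $(2,2)$ on $X$. If $r\eta$ restricts to zero in $H^6(F)$, then $\int_F r^2\geq0$.
\end{itemize}

The second one is a case of the Hodge--Riemann relations for intersection cohomology (see \cite{Sa} or \cite{dCM2}, \S2.2). Indeed the natural map $H^*(X)\to H^*(F)\to IH^*(F)$ respects the Hodge types, the product with $\eta$ and the intersection numbers on $F$. So it sends $r$ to a primitive real class of type $(2,2)$.

\section{A blow-up of a spherical Fano variety}

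Let $V=\mathbb H^2$, regarded as the Hermitian space $\C^4$ with an antilinear isometry $j$ such that $j^2=-1$. Let $K=Sp(2)$ be the group of unitary maps which commute with $j$. We identify $\mathfrak k^*$ with the Hermitian operators which anticommute with $j$, so that the restriction from $\mathfrak u(V)^*$ is $A\mapsto A-jAj^{-1}$. The dominant weight $(\lambda_1,\lambda_2)$ corresponds to the operators with eigenvalues $\pm\lambda_1,\pm\lambda_2$.

Let $G=Gr(2,V)$ and let $S$ be its tautological bundle. We define
\[Y=\{([v:t],U)\in\PP(V\oplus\C)\times G\ :\ v\in U\}.\]
This is the bundle of lines in $S\oplus\cO$. Let $H$ and $Q$ be the hyperplane classes coming from $\PP(V\oplus\C)$ and from $G$. Then $c_1(Y)=3H+3Q$, so $Y$ is a Fano sixfold. Given $x,y>0$, we put on $Y$ the combination of the two standard forms with class $xH+yQ$.

We normalize $[v:t]$ by $|v|^2+|t|^2=1$ and $t\geq0$. Write $v=|v|e$ with $e\in U$ a unit vector. Then $U$ has an orthonormal basis
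\begin{equation}\label{normal}
e,\quad u=c\,je+sf\qquad(c,s\geq0,\ \ c^2+s^2=1),
\end{equation}
where $f$ is a unit vector orthogonal to $e$ and $je$. The number $c$ is the modulus of the $K$-invariant complex symplectic form of $V$ on $e\wedge u$. Hence $s^2$ is a smooth function on $G$, and it vanishes exactly when $jU=U$. We define two functions $a,b\geq0$ on $Y$ by
\begin{equation}\label{ab}
a=x|v|^2,\qquad b(a+b)=y(a+y)s^2 .
\end{equation}
They are continuous, and $b$ is smooth where $a>0$.

\begin{lem}\label{moment}
We have $\lambda=(a+b,b)$. The map $(a,b)$ identifies $Y/K$ with the rectangle $[0,x]\times[0,y]$. In particular, $Y$ is multiplicity free.
\end{lem}

{\em Proof.} The moment map of $U(V)$ is $a\,ee^*+y(ee^*+uu^*)$, and $ju=-ce+s\,jf$. Thus the moment map $\Phi$ of $K$ preserves the plane spanned by $e$ and $jf$, where its matrix is
\[\begin{pmatrix}a+ys^2&ycs\\ ycs&-ys^2\end{pmatrix}.\]
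The trace is $a$ and the determinant is $-y(a+y)s^2$, so the eigenvalues are $a+b$ and $-b$. On the orthogonal plane they are the opposite ones.

The group $K$ is transitive on the quaternionic orthonormal bases $(e,f)$. So, by (\ref{normal}), an orbit is determined by $|v|$ and $s$. For fixed $a$, the function $b$ increases from $0$ to $y$ when $s$ goes from $0$ to $1$. $\square$

\medskip

The orbit over the vertex $(a,b)=(x,0)$ is
\[Z=\{([v:0],\ \C v\oplus\C jv)\}\cong\PP(V).\]
Its projection to $G$ is the twistor fibration $\PP^3\to\mathbb{HP}^1=S^4$. The map $U\mapsto jU$ is an antiholomorphic isometry of $G$, so the K\"ahler form of $G$ vanishes on this $S^4$. Therefore the form induced on $Z$ is $x$ times the standard form of $\PP(V)$.

\begin{lem}\label{circle}
The function $\Psi=x-a+b$ satisfies the hypotheses of \S\ref{cuts}, with zero set $Z$ and with $z_0=\min(x,y)$.
\end{lem}

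{\em Proof.} Clearly $\Psi\geq0$, with equality exactly on $Z$. On $\{\Psi<z_0\}$ we have $a>0$ and $b<y$. So there $\Psi$ is smooth, $v\neq0$ and $s<1$. We have to show that the flow of $\Psi$ has minimal period one at each point of this set outside $Z$.

1) Suppose $s=0$, so that $t\neq0$. The function $b$ has a minimum at such a point, hence $d\Psi=-da$. The flow of $-a$ rotates the coordinate $t$ and preserves the locus $s=0$. So the two flows agree on this locus. The minimal period is one because $v$ and $t$ are non-zero.

2) Suppose $s>0$. Then $\lambda$ is regular and $\Psi=x-\lambda_1+2\lambda_2$. By \S\ref{ham}, the flow at time $\theta$ moves the point by the element $g_\theta\in K$ which acts by $\exp(-2\pi i\theta)$ and $\exp(-4\pi i\theta)$ on the eigenlines of $\Phi$ for $\lambda_1$ and $-\lambda_2$. In particular $g_1=1$. These two lines span $\C e\oplus\C jf$.

Suppose that $g\in K$ fixes the point. Then $ge=\zeta e$ for some $\zeta$, so $g(je)=\bar\zeta\,je$. Moreover $g$ preserves $\C u$, and $c,s\neq0$, so $gf=\bar\zeta f$. Thus $g$ is the scalar $\zeta$ on $\C e\oplus\C jf$. The element $g_\theta$ is scalar on this plane only if $\theta\in\Z$. $\square$

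\medskip

Let $M$ be the blow-up of $Y$ along $Z$, and set $D=H+Q-E$.

\begin{prop}\label{forms}
Every combination of $H$, $Q$ and $D$ with positive coefficients is the class of a symplectic form on $M$, and these forms are joined by paths of symplectic forms. Each of them admits a multiplicity free Hamiltonian action of $K$. Moreover
\[c_1(M)=H+Q+2D,\]
so one of them is monotone.
\end{prop}

{\em Proof.} By Lemma \ref{circle} we can cut at any level $0<z<\min(x,y)$. The cuts form a smooth proper family over the convex set of such triples $(x,y,z)$, so we can regard them as a family of forms on one manifold. Their classes are
\[xH+yQ-zE=(x-z)H+(y-z)Q+zD .\]
The function $\Psi$ is $K$-invariant. By Lemma \ref{moment}, the cut has exactly one $K$-orbit over each point of the rectangle with $a-b\leq x-z$. Finally $c_1(M)=3H+3Q-2E$, which corresponds to $(x,y,z)=(3,3,2)$. $\square$

\medskip

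In the coordinates $(a,b)$, the moment polytope of the monotone form is the pentagon with vertices $(0,0)$, $(1,0)$, $(3,2)$, $(3,3)$, $(0,3)$. The manifold $M$ is simply connected because $Y$ is. A maximal torus has $18$ fixed points on $Y$, four of which lie on $Z$. At a point of $Z$ the subgroup $Sp(1)$ which fixes $e$ acts on the normal space as $\C\oplus\C^2$, so the three normal weights are distinct. Hence the torus has $26$ fixed points on $M$.

\section{Lefschetz classes of the blow-up}

In this section we study the cohomology ring of $M$. Besides $H$, $Q$ and $E$ we need the difference of the two Schubert classes of codimension two of $G$, and two classes built from it:
\[p=c_2(V/S)-c_2(S)=Q^2-2c_2(S),\qquad r=p-2H^2,\qquad w=p+2HE+E^2 .\]
The odd cohomology of $M$ is zero. The classes $H,Q,E$ are a basis of $H^2(M)$, and $Q^2,QH,r,p,HE,E^2$ are a basis of $H^4(M)$.

\begin{lem}\label{ring}
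In $H^*(M)$ we have
\[pQ=0,\qquad p^2=Q^4,\qquad QE=rE=0,\qquad Qw=Dw=0 .\]
Moreover $pH^4=1$, and the non-zero monomials of top degree in $H$, $Q$, $E$ are
\[\begin{array}{|c|c|c|c|c|c|c|}\hline
H^2Q^4&H^3Q^3&H^4Q^2&H^3E^3&H^2E^4&HE^5&E^6\\ \hline
2&2&1&1&-1&1&1\\ \hline
\end{array}\]
\end{lem}

{\em Proof.} The first two relations hold in $G$. The push-forward of $H^{2+i}$ from $Y$ to $G$ is $c_i(V/S)$. This gives $pH^4$ and the monomials without $E$.

The restriction of $S$ to $Z$ is the sum of $\cO(-1)$ and of its conjugate, so $c(S)|_Z=1-H^2$. Thus $Q|_Z=0$ and $p|_Z=2H^2$, whence $QE=rE=0$. On $Z$ the bundle $TG=\mathrm{Hom}(S,V/S)$ has total Chern class $(1-H^2)^4/(1-4H^2)=1$. The relative tangent bundle of $Y\to G$ has total Chern class $(1+H)(1+2H)$, and $c(TZ)=(1+H)^4$. Therefore
\[c(N)^{-1}=\frac{(1+H)^3}{1+2H}=1+H+H^2-H^3,\]
and (\ref{segre}) gives the other monomials.

It is now clear that $Qw=0$. Since $pE=2H^2E$, we get $Dw=pH-HE^2-E^3$. By the relation $H^3-QH^2+c_2(S)H=0$, the space $H^6(M)$ is spanned by $H^3$, $H^2E$, $HE^2$ and the multiples of $Q$. The class $Dw$ is killed by $Q$, and its products with the first three classes are $1-0-1$, $0-1+1$ and $0+1-1$. So it is zero by Poincar\'e duality. $\square$

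\begin{lem}\label{lefschetz}
Let $L=xH+yQ-zE$ with $0<z\leq\min(x,y)$. Then $L^6>0$ and $L^4$ is injective on $H^2(M)$. If $z<x$, then $L^2$ is injective on $H^4(M)$, so $L$ is a Lefschetz class. If $z=x$, the kernel of $L^2$ on $H^4(M)$ is spanned by $w$.
\end{lem}

{\em Proof.} We can suppose $x=1$, so $z\leq1$ and $z\leq y$.

1) We have
\[L^6=30y^4+40y^3+15y^2-20z^3-15z^4-6z^5+z^6>55z^3-41z^3>0 .\]

2) In the basis $H,Q,-E$ of $H^2(M)$, the form $L^4\alpha\beta$ has matrix
\[\begin{pmatrix}2y^2(y+1)(y+3)-4z^3-z^4&m_1&m_2\\ m_1&d_1&0\\ m_2&0&d_2\end{pmatrix},\]
where
\begin{align*}
m_1&=4y(y+1)(2y+1),& d_1&=(2y+1)(6y+1)>0,\\
m_2&=-z^2(6+4z+z^2),& d_2&=-z(4+6z+4z^2-z^3)<0 .
\end{align*}
Its determinant is $d_1d_2(g_2-g_1)$, with
\[g_1=\frac{10y^2(y+1)(2y^2+y+1)}{6y+1},\qquad
g_2=z^3\left(\frac{(6+4z+z^2)^2}{4+6z+4z^2-z^3}-4-z\right).\]
We have $g_1>5y^2$ because $4y^3+6y^2-2y+1>0$. We have $g_2<5z^3$ because
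\[(9+z)(4+6z+4z^2-z^3)-(6+4z+z^2)^2=10z+14z^2-13z^3-2z^4>0 .\]
Since $z^3\leq y^2$, the determinant is not zero.

3) Consider the form $L^2\alpha\beta$ on $H^4(M)$. We have $L^2pr=p^2H^2-2pH^4=0$. So, by Lemma \ref{ring}, the span of $Q^2,QH,r$ is orthogonal to the span of $p,HE,E^2$. Setting $q=1+4y+2y^2$, the two blocks are
\[\begin{pmatrix}2&2+4y&-2q\\ 2+4y&q&-4y-4y^2\\ -2q&-4y-4y^2&4y^2-2\end{pmatrix}\]
and
\[\begin{pmatrix}2&2z^2&-4z-2z^2\\ 2z^2&-2z-z^2&(1+z)^2\\ -4z-2z^2&(1+z)^2&z^2-2z-1\end{pmatrix}.\]
Their determinants are
\[-8y^2(1+2y+2y^2)^2\qquad\mbox{and}\qquad-2(1-z)^2(1+2z+2z^2)^2 .\]
Only the second one can vanish, and only for $z=1$. In that case the second block has rank two and its kernel is spanned by $(1,2,1)$, that is, by $w$. $\square$

\section{Comparison with Fano varieties}

Let $X$ be a smooth Fano variety. Recall that $H^2(X,\Z)=Pic(X)$ and that the nef cone is rational polyhedral. Every nef divisor is semiample, and if it is not ample it has degree zero on some rational curve (see \cite{KM}, Chapter 3). The following lemma is a symplectic form of the argument of \cite{Wi1,Wi2}.

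\begin{lem}\label{nef}
Let $X$ be a smooth Fano variety and let $\cC\subset H^2(X)$ be an open convex cone which contains $c_1(X)$. Suppose that every element of $\cC$ is a Lefschetz class, and is the class of a symplectic form joined to a K\"ahler form by a path of symplectic forms. Then every class in the closure of $\cC$ is nef.
\end{lem}

{\em Proof.} It is enough to show that the rational points of $\cC$ are ample. If one of them is not, the segment joining it to $c_1(X)$ contains a rational class $L\in\cC$ which is nef but not ample. Let $\varphi:X\to X'$ be the morphism defined by a base point free multiple of $L$. By (A) it is semismall. Let $n=\dim X$.

Among the rational curves of $L$-degree zero choose one whose anticanonical degree $\ell\geq1$ is minimal. Let $\beta$ be its class, and let $\cM$ be the space of unmarked stable maps of genus zero and class $\beta$. All the components of such a map have $L$-degree zero. By the minimality of $\ell$, its domain is irreducible and it is birational onto its image. Every component of $\cM$ has dimension at least the expected one, namely $n-3+\ell\geq n-2$.

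On the other hand these curves cannot break. So, by bend and break, only finitely many of them pass through two given distinct points. Hence the space of curves in $\cM$ with two points having distinct images maps to $X\times X$ with finite fibres. The image is contained in $X\times_{X'}X$, so $\dim\cM+2\leq n$.

Thus $\ell=1$ and $\cM$ is purely of the expected dimension $n-2$. Its virtual class is then its fundamental cycle (see \cite{BF}). Let $A$ be a very ample class. The Gromov--Witten invariant of class $\beta$ with $n-2$ insertions $A^2$ is $\int_{\cM}\vartheta^{\,n-2}$, where $\vartheta$ is the class of the curves which meet a linear section of codimension two. This class is ample, because it is the pull-back of the polarization of the Chow variety by a finite map. So the invariant is positive.

The algebraic invariants agree with the symplectic ones (see \cite{LT,Si}), which are constant along paths of symplectic forms. Take a symplectic form of class $L$ as in the statement, and a compatible almost complex structure. Then $\beta$ is represented by a non-constant pseudoholomorphic stable map, so $L\cdot\beta>0$. This contradicts the choice of $\beta$. $\square$

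\medskip

We can now prove the main result. We give $M$ the monotone form of Proposition \ref{forms}, and we give $\PP^k$ its monotone form and the standard action of the torus $T^k$.

\begin{thm}\label{main}
For every $k\geq0$, the product $M\times\PP^k$ is a compact, simply connected, monotone, multiplicity free Hamiltonian $(Sp(2)\times T^k)$-manifold of dimension $12+2k$. It is not symplectic deformation equivalent to any smooth Fano variety. In particular, no complex structure is compatible with its symplectic form.
\end{thm}

{\em Proof.} The first assertion follows from Proposition \ref{forms}, and the third one follows from the second one by Kodaira's theorem. Suppose that a smooth Fano variety $X$, of dimension $n=6+k$, is deformation equivalent to $M\times\PP^k$. Let $h$ be the hyperplane class of $\PP^k$ (zero if $k=0$). Then
\[H^*(X)=H^*(M)[h]/(h^{k+1}),\qquad c_1(X)=H+Q+2D+(k+1)h .\]

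I) {\em The classes $H$, $Q$, $D$ and $h$ are semiample.} Let $\cC$ be the cone of their combinations with positive coefficients. The sum of Lefschetz classes of two factors is a Lefschetz class of the product, as one sees by taking the tensor product of the corresponding representations of $\mathfrak{sl}_2$. So $\cC$ consists of Lefschetz classes by Lemma \ref{lefschetz}. The other hypothesis of Lemma \ref{nef} holds by Proposition \ref{forms}. Hence the four classes are nef, and therefore semiample.

II) {\em There is an irreducible fourfold $F\subset X$ on which $Q$, $D$ and $h$ restrict to zero.} Let $L=Q+D=H+2Q-E$; this is the case $z=x$ of Lemma \ref{lefschetz}. Choose $m>0$ such that $mL$ and $mh$ are base point free, and let $\varphi$ be the product of the two associated morphisms. Then $m(L+h)$ is the pull-back of an ample class. It is not a Lefschetz class, because $w\neq0$ and
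\[(L+h)^{n-4}w=h^{k+2}w=0 .\]
By (A) there is an irreducible subvariety $\Sigma$, of some codimension $\kappa$, with $\dim\varphi(\Sigma)<n-2\kappa$. The classes $L$ and $h$ come from the target of $\varphi$. So every monomial in $L$ and $h$ of degree greater than $\dim\varphi(\Sigma)$ kills $[\Sigma]$.

Write $[\Sigma]\equiv h^i\gamma$ modulo $h^{i+1}$, where $0\leq i\leq k$ and $\gamma$ is a non-zero element of $H^{2d}(M)$, with $d=\kappa-i$. Then $h^{k-i}[\Sigma]=h^k\gamma\neq0$. Hence
\[k-i\leq\dim\varphi(\Sigma)<6+k-2d-2i\leq(6-2d)+(k-i).\]
It follows that $d\leq2$ and that $L^{6-2d}h^{k-i}[\Sigma]=0$, i.e. $L^{6-2d}\gamma=0$. By Lemma \ref{lefschetz}, $d=2$ and $\gamma$ is a multiple of $w$.

Intersect $\Sigma$ with $k-i$ general members of $|mh|$. We obtain an effective cycle of dimension four whose class is a non-zero multiple of $h^kw$. This class is killed by $Q$, $D$ and $h$. Let $F$ be a component of the cycle. Since $Q$ is nef and $c_1(X)$ is ample, we get $Q\cdot c_1(X)^3\cdot F=0$. So the morphism defined by a multiple of $Q$ contracts $F$ to a point, and $Q|_F=0$ in $H^2(F)$. The same argument applies to $D$ and $h$.

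III) {\em The fourfold $F$ contradicts (B).} The products of divisor classes span a Hodge substructure of $H^4(X)$ of type $(2,2)$ and of codimension at most one. A Hodge structure of weight four and rank one has type $(2,2)$. So all of $H^4(X)$ has this type, and in particular so does $r$.

Let $\eta=c_1(X)$. By II), the classes $\eta$, $H$ and $E=H+Q-D$ have the same restriction to $F$. Since $rE=0$, the class $r\eta$ restricts to zero on $F$. Now we integrate on $F$ the relation $Q^4=p^2=(r+2H^2)^2$, and we find
\[0=\int_Fr^2+4\int_F\eta^4 .\]
As $\eta$ is ample, $\int_Fr^2<0$. This is impossible by (B). $\square$

\end{document}
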